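\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\dmin}{d_{\mathrm{min}}}
\newcommand{\Db}{\overline{\Delta}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tv}{tv}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[The smoothing parameter and sandpile mixing]{The smoothing parameter determines the mixing time of the abelian sandpile}
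\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jerison, Levine and Pike bounded the mixing time of the sandpile Markov chain on an $n$-vertex graph by a constant times $n\eta^2$, where $\eta$ is the smoothing parameter of the Laplacian lattice, and proved cutoff on the complete graph. We prove the converse for every graph: $n\eta^2$ is within a universal factor of $\tmix+n\log n$. We also find the sharp constant, showing that
$\tmix=\frac1{4\pi}n\eta^2+O(n\log n+d_*^2n\log\log n)$, where $d_*$ is the second largest degree. On every sequence of regular graphs of diverging degree, the chain has total variation cutoff at its $L^2$ mixing time. The proofs rest on a monotonicity property of R\'enyi divergences. The same property shows that the total variation and $L^2$ mixing times of Brownian motion on a flat torus agree up to a universal factor, which answers a question of Saloff-Coste.
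\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Fix a simple connected graph $G=(V,E)$ on $n$ vertices that is not a tree, and a sink $s\in V$. Write $\Db$ for the Laplacian matrix of $G$, and $\Delta$ for $\Db$ with the row and column of $s$ removed. One step of the \emph{sandpile chain} drops a chip on a uniformly random vertex and then stabilizes. On recurrent states this is a random walk on the sandpile group $\G=\Z^{n-1}/\Delta\Z^{n-1}$. The steps are taken either at integer times or at the rings of a rate one Poisson clock. Let $\tv(t)$ be the total variation distance to the uniform distribution at time $t$, let $\tmix(\e)$ be the first time at which $\tv(t)\le\e$, and put $\tmix=\tmix(1/4)$.

Jerison, Levine and Pike \cite{JLP} described the eigenvalues of the chain. They are the averages $\lambda_h=\frac1n\sum_v h(v)$, where $h$ ranges over the group $\HH$ of functions from $V$ to the unit circle with $h(s)=1$ and $h(v)^{\deg v}=\prod_{u\sim v}h(u)$ for all $v$. We treat the two time conventions together by setting
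\[
\begin{array}{lll}
\kappa_h=1-\Re\lambda_h, &\quad \Lambda=\Delta\Z^{n-1} &\quad\text{in continuous time,}\\[2pt]
\kappa_h=1-|\lambda_h|, &\quad \Lambda=\Db\Z^{n} &\quad\text{in discrete time.}
\end{array}
\]
Unless we say otherwise, every statement holds in both conventions. With $\Lambda^*$ the dual lattice, define the \emph{spectral time} $\tau$ and the \emph{smoothing parameter} $\eta$ by $Z(\tau)=\Theta(\eta)=5/4$, where
\[
Z(t)=\sum_{h\in\HH}e^{-2t\kappa_h},\qquad \Theta(r)=\sum_{x\in\Lambda^*}e^{-\pi r^2\|x\|^2}.
\]
The squared $L^2$ distance to equilibrium equals $Z(t)-1$ in continuous time and is at most $Z(t)-1$ in discrete time. The general mixing bound of \cite[Theorem 1.2]{JLP} reads
\begin{equation}\label{e.JLP}
\tmix-1\le\tau\le\frac{\pi}{16}\,n\eta^2 .
\end{equation}
For the complete graph, \cite[Theorem 1.3]{JLP} adds a matching lower bound and proves cutoff at $\frac1{4\pi^2}n^3\log n$. That lower bound comes from an explicit distinguishing statistic.

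Our first result reverses \eqref{e.JLP} on all graphs. Here and below, $C$ denotes a universal constant whose value may change from line to line.

\begin{theorem}\label{t.converse}
For every $G$,
\begin{equation}\label{e.conv1}
\tau\le C\,\tmix\log\Big(2+\frac{n}{\tmix}\Big)
\end{equation}
and
\begin{equation}\label{e.conv2}
C^{-1}n\eta^2\le \tmix+n\log n\le C\,n\eta^2 .
\end{equation}
\end{theorem}

The cycle shows that neither the logarithm in \eqref{e.conv1} nor the term $n\log n$ in \eqref{e.conv2} can be dropped. If $G$ has exponentially many spanning trees, then $\tau$ is at least of order $n$, because $Z(t)\ge|\G|e^{-4t}$. In that case \eqref{e.conv1} says that $\tmix$ and $\tau$ have the same order.

The next two results identify the constants. Let $d_*$ be the second largest entry of the degree sequence, and put
\[
T=d_*^2\,n .
\]

\begin{theorem}\label{t.window}
For every $G$ and every $0<\e\le1/2$,
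\[
\tau-3T\log\Big(2+\frac{\tau}{T}\Big)-CT\log\frac1\e\;\le\;\tmix(1-\e)\;\le\;\tmix(\e)\;\le\;\tau+CT\log\frac1\e .
\]
In particular, along any sequence of graphs with $\tau\gg T$ there is cutoff at time $\tau$.
\end{theorem}

\begin{theorem}\label{t.smoothing}
For every $G$ we have $\big|\tau-\frac1{4\pi}n\eta^2\big|\le C(n\log n+T)$. Hence, for fixed $0<\e<1$,
\[
\tmix(\e)=\frac{n\eta^2}{4\pi}+O\Big(n\log n+d_*^2n\log\Big(2+\frac{\eta^2}{d_*^2}\Big)\Big),
\]
and there is cutoff at time $\frac1{4\pi}n\eta^2$ whenever $\eta^2\gg d_*^2+\log n$.
\end{theorem}

One always has $\tau\le CT\log n$ and $\eta^2\le Cd_*^2\log n$. So on every graph the mixing window has width $O(T\log\log n)$. On the complete graph the width is $O(T)$ by \cite{JLP}. We have not been able to decide whether the extra factor is ever needed.

When the degrees are large and comparable, the hypothesis $\tau\gg T$ holds automatically, with no assumption of expansion or symmetry.

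\begin{theorem}\label{t.regular}
Along every sequence of connected $d$-regular graphs with $d\to\infty$, the sandpile chain has cutoff at time $\tau$. If in addition $d^2\log d\gg\log n$, then the cutoff time is $\frac1{4\pi}n\eta^2$. The same conclusions hold for irregular graphs with minimum degree $d\to\infty$ and $d_*^2\ll d^2\log d$.
\end{theorem}

The location can often be evaluated. In discrete time it is $\frac1{4\pi^2}d^2n\log n$ for the $d$-dimensional hypercube, and for Erd\H os--R\'enyi graphs of mean degree $d\gg\log n$; see Section~\ref{s.examples}.

\subsection{Total variation and $L^2$ mixing in other settings}

Our lower bounds do not construct a distinguishing statistic. Instead we show directly that mixing in total variation forces mixing in $L^2$ soon afterwards. This part of the argument is not specific to sandpiles.

\begin{theorem}\label{t.general}
\textup{(a)} Let $M$ be a closed connected Riemannian manifold with nonnegative Ricci curvature and normalized volume $U$. Let $f_t$ be the density of Brownian motion started from a point, and let $\tv(t)$ be the total variation distance of its law from $U$. Then for all $t>0$,
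\[
\|f_{4t}\|_{L^2(U)}\le\frac1{1-\tv(t)} .
\]
\textup{(b)} Consider a rate one random walk on a nontrivial finite abelian group, whose jump law has generating support and smallest atom $\mu_\star$. Its $L^2$ distance to equilibrium is at most $1/2$ at time $C\,\tmix\log\big(2+\frac1{\mu_\star\tmix}\big)$.
\end{theorem}

Saloff-Coste asked whether the total variation and $L^2$ mixing times of Brownian motion on a flat torus are comparable; see \cite[Problem 11]{SC} and the formulation in \cite{DR}. Dadush and Regev \cite{DR} showed that a comparison up to a polylogarithmic factor in the dimension follows from their reverse Minkowski conjecture, which was later proved in \cite{RS}. Part (a) removes the dependence on the dimension.

\subsection{Related work}

Hough, Jerison and Levine \cite{HJL} located the cutoff of the sandpile chain on the square torus, and Hough and Son \cite{HS} did so for periodic tilings. Both papers rely on a detailed analysis of the Green function, and find that the total variation and $L^2$ times agree. Theorem~\ref{t.window} shows that this agreement holds on all graphs with $\tau\gg T$. Kaiser, Sava-Huss and Wang \cite{KSW} showed that the mixing time on Sierpi\'nski gasket graphs has order $n\log n$.

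The closest general result is due to Blachar, Hermon and Salez \cite{BHS}. For continuous time walks on abelian groups with spectral gap $\gamma$, they bound the mixing window by a constant times
\[
\sqrt{\gamma^{-1}\,\tmix\max\big\{1,\log\tfrac1{\mu_\star\tmix}\big\}}.
\]
Thus cutoff is equivalent to $\gamma\,\tmix\to\infty$ when $\mu_\star\tmix$ is bounded below, and they deduce cutoff on the gasket. Their theorem does not say where the cutoff occurs, and for sandpiles the required lower bound on $\tmix$ must come from elsewhere. Our results supply both the lower bound and the location. When $1/\gamma$ has order $T$ and $\tmix$ has order $T\log n$, they also shrink the window from $T\sqrt{\log n}$ to $T\log\log n$. For much larger $\gamma$, the window of \cite{BHS} can be the smaller one. Hermon, Huang and Salez \cite{HHS} compare total variation and uniform mixing on abelian groups up to a factor of the number of generators.

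Our method builds on Salez's inequality between varentropy and entropy dissipation \cite{Sal}, and on its discrete versions in \cite{PS,BHS}. Salez's inequality is the case $p=1$ of \eqref{e.heat} below. We use such an inequality at other orders $p$ as well, and integrate it in $p$, in the manner of Gross \cite{Gross}. The use of log-Lipschitz bounds in place of the chain rule comes from Pedrotti and Salez \cite{PS}. It is classical that the $L^p$ mixing times with $p>1$ are comparable \cite{CS}, so the difficulty is to cross $p=1$. For noisy binary linear codes, a comparison across $p=1$ is contained in work of Samorodnitsky \cite{Sam}.

\subsection{Outline}

Section~\ref{s.chain} collects what we need from \cite{JLP}. Section~\ref{s.renyi} contains the main argument and proves Theorem~\ref{t.general} and \eqref{e.conv1}. Section~\ref{s.lsi} proves a logarithmic Sobolev inequality on the sandpile group and deduces Theorem~\ref{t.window}. Section~\ref{s.smoothing} compares $\tau$ with $\eta$, which gives \eqref{e.conv2} and Theorem~\ref{t.smoothing}. Section~\ref{s.examples} proves Theorem~\ref{t.regular} and works out examples.

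\subsection{Notation}

On a finite group, $U$ is the uniform distribution. Densities, the norms $\|\cdot\|_p$ and the expectation $\EE$ of a function refer to $U$, and $\hat f(\chi)=\EE[f\chi]$. For a probability $\nu$ and $F\ge0$, we write $\Ent_\nu(F)=\nu(F\log F)-\nu(F)\log\nu(F)$. The Euclidean norm is $\|\cdot\|$, and $a\ll b$ means $a/b\to0$. Cutoff at time $t$ means $\tmix(\e)/t\to1$ for every $0<\e<1$.

\section{The Sandpile Chain}\label{s.chain}

\subsection{Spectral properties}

Let $\sigma_v\in\G$ be the class of one chip at $v$, with $\sigma_s=0$. The chain adds $\sigma_v$ for a uniform $v\in V$. These elements generate $\G$ and satisfy
\begin{equation}\label{e.relation}
\sum_{u\in V}\Db(u,v)\,\sigma_u=0\qquad(v\in V).
\end{equation}
We identify $h\in\HH$ with the character that sends $\sigma_v$ to $h(v)$. The spectral gap is $\gamma=\min_{h\ne1}\kappa_h$.

Let $\Z_0^n$ be the lattice of integer vectors with sum zero. Put $\Lambda_0=\Z^{n-1}$ in continuous time. In discrete time let $\Lambda_0=(\Z_0^n)^*$, which is the orthogonal projection of $\Z^n$ onto $\one^\perp$. We use three published facts.

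\begin{enumerate}
\item[(F1)] \cite[Section 3]{JLP} There is an isomorphism $\Lambda^*/\Lambda_0\cong\HH$. It is given by $h(v)=e^{2\pi i(x_v-x_s)}$, where $x_s=0$ in continuous time. If $x_h$ is a shortest vector in the coset of $h$, then
\[
8\|x_h\|^2\le n\kappa_h\le2\pi^2\|x_h\|^2 .
\]
\item[(F2)] \cite[Theorem 2.11 and Proposition 3.1]{JLP} The gap satisfies $\gamma\ge8/T$.
\item[(F3)] \cite[Lemma 3.3]{MR} If a lattice $L$ of rank $k$ contains $k$ independent vectors of length at most $b$, and $\pi r^2\ge b^2\log(2k(1+1/\e))$, then $\sum_{x\in L^*}e^{-\pi r^2\|x\|^2}\le1+\e$.
\end{enumerate}

The second inequality in \eqref{e.JLP} is immediate from (F1). We also have
\begin{equation}\label{e.etabounds}
\log n\le\pi\eta^2\le(d_*^2+d_*)\log(10n).
\end{equation}
The lower bound holds because $\Lambda_0$ contains $n$ nonzero vectors of length at most $1$. For the upper bound, apply (F3) to the columns of $\Db$, omitting one vertex of largest degree. In continuous time, delete the sink coordinate of each column first.

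\subsection{Mixing times}

\begin{lemma}\label{l.basic}
\textup{(a)} $\tv(t)\le\frac14e^{-\gamma(t-\tau)}$ for $t\ge\tau$.

\textup{(b)} If $Z(t)\le K$, then $\tau\le t+\log(4K)/(2\gamma)$.

\textup{(c)} $1/\gamma\le2\tmix$.
\end{lemma}

\begin{proof}
Cauchy--Schwarz and Plancherel give $4\tv(t)^2\le Z(t)-1$. Together with $Z(t+t')-1\le e^{-2\gamma t'}(Z(t)-1)$, this proves (a) and (b). For (c), take a character with $\kappa_h=\gamma$. Its expectation at time $t$ has modulus $e^{-\gamma t}$ or $(1-\gamma)^t$. This modulus is at least $1-\gamma t$ and at most $2\tv(t)$. Now take $t=\tmix$.
\end{proof}

\section{R\'enyi Divergences}\label{s.renyi}

For a family of positive probability densities $f_t$, consider the R\'enyi divergence
\[
D(p,t)=\frac1{p-1}\log\EE f_t^p .
\]
In both settings below it extends smoothly to $p=1$, so a differential inequality proved for $p\ne1$ holds at $p=1$ too. With $\alpha=p-1$ and $f=f_t$, differentiation gives
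\begin{equation}\label{e.dp}
\partial_pD=\frac{\Ent_{fU}(f^{\alpha})}{\alpha^2\,\EE f^p}.
\end{equation}
So an entropy inequality for the law at time $t$ tells us how much time must pass to pay for an increase in $p$. Orders below $1$ are controlled by total variation:
\begin{equation}\label{e.overlap}
\EE f^p\ge\EE\min(f,1)=1-\|fU-U\|_{\mathrm{TV}}\qquad(0<p<1).
\end{equation}

\subsection{The heat kernel}

The argument is shortest for diffusions.

\begin{proof}[Proof of Theorem~\ref{t.general}(a)]
The statement is invariant under scaling time, so take the generator to be the Laplace--Beltrami operator. Put $f=f_t$ and $I=\EE[f^p|\nabla\log f|^2]/\EE f^p$. Integration by parts gives $\partial_tD=-pI$. Under nonnegative Ricci curvature, the local logarithmic Sobolev inequality \cite[Theorem 5.5.2]{BGL} states that
\[
\Ent_{fU}(F)\le t\,\EE\big[f\,|\nabla F|^2/F\big]
\]
for smooth positive $F$. Taking $F=f^\alpha$ in \eqref{e.dp} gives $\partial_pD\le tI$, that is,
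\begin{equation}\label{e.heat}
\partial_pD\le-\frac tp\,\partial_tD .
\end{equation}
Hence $p\mapsto D(p,pc)$ is nonincreasing for each $c>0$. With $c=2t$ we get $D(2,4t)\le D(1/2,t)$, which says that $\|f_{4t}\|_2\,\EE\sqrt{f_t}\le1$. Now apply \eqref{e.overlap}.
\end{proof}

\subsection{Random walks on abelian groups}

Let $\Gamma$ be a finite abelian group. Let $\mu$ be a probability on $\Gamma$ whose support $S$ generates $\Gamma$, and suppose $\mu(a)\ge1/m$ for all $a\in S$. Let $X_t$ be the rate one walk with jump law $\mu$, started at $0$. For a character $\chi$, put $\phi(\chi)=\sum_a\mu(a)(1-\Re\chi(a))$, so that $|\EE\chi(X_t)|=e^{-t\phi(\chi)}$.

The substitute for the local logarithmic Sobolev inequality is Wu's inequality for Poisson processes \cite{Wu}. If $\nu$ is the compound Poisson law on $\Gamma$ with finite jump intensity $\Pi$, then for every $F>0$,
\begin{equation}\label{e.wu}
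\Ent_\nu(F)\le\sum_{x,z}\nu(x)\Pi(z)\Big[F(x+z)\log\frac{F(x+z)}{F(x)}-F(x+z)+F(x)\Big].
\end{equation}
To compare the right side with $-\partial_tD$, we must prevent the density from dropping too fast along a jump. We arrange this by adding a little geometric noise.

\begin{prop}\label{p.cross}
Suppose $t_0>0$ and the law of $X_{t_0}$ is within $1-\e$ of $U$ in total variation. Let
\begin{equation}\label{e.params}
\ell=\log\Big(2+\frac m{t_0}\Big),\qquad 0<\delta\le\frac1{224\,\ell},\qquad t_1=(1+448\,\ell\delta)\,t_0+\min(t_0,m),
\end{equation}
so that $t_1\le4t_0$. Then there is a probability density $f$ on $\Gamma$ with
\[
\EE f^{1+\delta}\le1/\e\qquad\text{and}\qquad|\hat f(\chi)|\ge e^{-t_1\phi(\chi)}\quad\text{for all }\chi .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the added noise.} Put $q=e^{-\ell}$ and $\theta=q^8$. Then $q\le1/2$ and $qm\le\min(t_0,m)$. Let $Y=\sum_{a\in S}N_a\,a$, where the $N_a$ are independent of each other and of the walk, with $\PP(N_a=j)=(1-\theta)\theta^j$ for $j\ge0$. Let $f_t>0$ be the density of $X_t+Y$. It has three useful properties.

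First, the lack of memory of $N_a$ gives
\begin{equation}\label{e.lip}
f_t(x+a)\ge\theta f_t(x)\qquad(x\in\Gamma,\ a\in S).
\end{equation}
Second, $\frac{1-\theta}{1-\theta z}=\exp\sum_{j\ge1}\frac{\theta^j}j(z^j-1)$. So $f_tU$ is compound Poisson, with jumps by $a$ of intensity $t\mu(a)$ and jumps by $ja$ of intensity $\theta^j/j$, for $a\in S$ and $j\ge1$. Third, for $|z|=1$ we have
\[
\Big|\frac{1-\theta}{1-\theta z}\Big|=\Big(1+\frac{2\theta(1-\Re z)}{(1-\theta)^2}\Big)^{-1/2}\ge e^{-q(1-\Re z)},
\]
and therefore
\begin{equation}\label{e.fourier}
|\hat f_t(\chi)|\ge e^{-(t+qm)\phi(\chi)}.
\end{equation}

\emph{Step 2: the two derivatives.} Fix $t\ge t_0$ and $p\in[\frac12,\frac32]$ with $p\ne1$, and write $f=f_t$ and $\alpha=p-1$. Define
\[
A(r)=\int_0^r ye^{\alpha y}\,dy,\qquad B(r)=e^{pr}-1-\frac p\alpha(e^{\alpha r}-1),\qquad R(r)=(e^{pr/2}-1)^2 .
\]
For a function $\varphi$ on $\R$ and $z\in\Gamma$, put
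\[
\langle\varphi\rangle_z=\frac{\EE\big[f^p\,\varphi(r_z)\big]}{\EE f^p},\qquad\text{where } r_z(x)=\log\frac{f(x+z)}{f(x)} .
\]
For $F=f^\alpha$, the bracket in \eqref{e.wu} equals $\alpha^2f(x)^\alpha A(r_z(x))$. By \eqref{e.dp},
\begin{equation}\label{e.dp2}
\partial_pD\le\sum_{a\in S}\Big(t\mu(a)\langle A\rangle_a+\sum_{j\ge1}\frac{\theta^j}j\langle A\rangle_{ja}\Big).
\end{equation}
Next, $\partial_tf(x)=\sum_a\mu(a)(f(x-a)-f(x))$. Translating the variable of summation gives $\partial_t\EE f^p=p\sum_a\mu(a)\EE[f^p(e^{\alpha r_a}-1)]$. Since also $\EE[f^p(e^{pr_a}-1)]=0$, we obtain
\begin{equation}\label{e.dt}
-\partial_tD=\sum_{a\in S}\mu(a)\langle B\rangle_a .
\end{equation}

\emph{Step 3: comparison.} The functions $A,B,R$ vanish at $0$. Their derivatives
\[
A'(r)=re^{pr}e^{-r},\qquad B'(r)=pe^{pr}(1-e^{-r}),\qquad R'(r)=pe^{pr}(1-e^{-pr/2})
\]
all have the sign of $r$. So it suffices to compare derivatives. Let $\rho\ge0$. We claim that for $r\ge-\rho$,
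\begin{equation}\label{e.compare}
R(r)\le B(r),\qquad A(r)\le2(1+\rho)B(r),\qquad A(r)\le16\,e^{7\rho/8}R(r).
\end{equation}
The first bound holds because $p\le2$. For the others we use $y/(1-e^{-y})\le1+y$ for $y>0$, and $p\ge1/2$. The ratio $A'/B'=r/(p(e^r-1))$ is decreasing in $r$, so it is at most $2(1+\rho)$. The ratio $A'/R'$ is at most $2(4+r)e^{-r}\le8$ when $r>0$. At $r=-y<0$ it equals
\[
\frac{e^{(1-p/2)y}}p\cdot\frac y{1-e^{-py/2}}\le2(4+y)e^{3y/4}\le16\,e^{7y/8}.
\]
This proves \eqref{e.compare}.

By \eqref{e.lip}, $r_{ja}\ge-8\ell j$. Moreover $\langle R\rangle_z=\|f^{p/2}(\cdot+z)-f^{p/2}\|_2^2/\EE f^p$, so the triangle inequality gives $\langle R\rangle_{ja}\le j^2\langle R\rangle_a$. Hence
\[
\langle A\rangle_a\le(2+16\ell)\langle B\rangle_a,\qquad \langle A\rangle_{ja}\le16\,q^{-7j}j^2\langle B\rangle_a .
\]
Insert these bounds in \eqref{e.dp2}, and note that $16\sum_jjq^j\le64q\le64\,t\mu(a)$. Using \eqref{e.dt} and $\ell\ge\log2$, we find
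\begin{equation}\label{e.main}
\partial_pD\le(66+16\ell)\,t\,(-\partial_tD)\le112\,\ell\,t\,(-\partial_tD).
\end{equation}

\emph{Step 4: integration.} Let $t(p)=t_0\exp(112\,\ell(p-1+\delta))$ for $|p-1|\le\delta$. By \eqref{e.main}, $D(p,t(p))$ is nonincreasing in $p$. Put $f=f_{t(1+\delta)}$. Comparing the two endpoints gives
\[
\EE f^{1+\delta}\cdot\EE f_{t_0}^{1-\delta}\le1 .
\]
Adding $Y$ does not increase the distance to $U$, so the second factor is at least $\e$ by \eqref{e.overlap}. Finally, $t(1+\delta)=t_0e^{224\ell\delta}\le(1+448\,\ell\delta)t_0$, and \eqref{e.fourier} gives the bound on $\hat f$.
\end{proof}

\subsection{Application to the sandpile chain}

In discrete time we need the moduli $|\lambda_h|$, whereas Proposition~\ref{p.cross} sees only real parts. We recover the moduli by also recording the number of steps modulo an integer $N$.

\begin{lemma}\label{l.lift}
Suppose the sandpile chain satisfies $\tv(t_0)\le1-\e$, where $t_0>0$ is an integer in the discrete case. Let $\ell,\delta,t_1$ be as in \eqref{e.params} with $m=n$, and let $p=1+\delta$. Then there are $N\ge1$ and functions $g_1,\dots,g_N$ on $\G$ such that
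\[
\frac1N\sum_j\|g_j\|_p\le\frac{e^2}\e\qquad\text{and}\qquad e^{-t_1\kappa_h}\le\frac{e^{20}}N\sum_j|\hat g_j(h)|\quad\text{for all }h\in\HH .
\]
\end{lemma}

\begin{proof}
In continuous time take $N=1$ and apply Proposition~\ref{p.cross}.

In discrete time take $N=\lceil\sqrt{t_0}\,\rceil$. Let $X_t$ be the rate one walk on $\Gamma=\G\times\Z/N\Z$ that jumps by $(\sigma_v,1)$ for a uniform $v\in V$. These jumps generate $\Gamma$ because $\sigma_s=0$. Let $K$ be the Poisson number of jumps up to time $t_0$. For $0\le i<N$, Stirling's formula gives
\[
\PP(K=t_0+i)\ge\frac1{e\sqrt{t_0}}\exp\Big(-\frac{i(i+1)}{2t_0}\Big)\ge\frac{e^{-2}}N .
\]
Given $K=t_0+i$, the first coordinate of $X_{t_0}$ has the law of the discrete chain at time $t_0+i$, which is within $1-\e$ of uniform. These $N$ values of $K$ cover all residues modulo $N$. Hence $\sum_x\min(\PP(X_{t_0}=x),1/|\Gamma|)\ge e^{-2}\e$.

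Apply Proposition~\ref{p.cross} with $e^{-2}\e$ in place of $\e$, and put $g_j=f(\cdot,j)$. Then $\frac1N\sum_j\|g_j\|_p\le\|f\|_p\le e^2/\e$. The characters of $\Gamma$ are the pairs $(h,\omega)$ with $\omega^N=1$, and $|\hat f(h,\omega)|\le\frac1N\sum_j|\hat g_j(h)|$. For each $h$, we can choose $\omega$ so that $\omega\lambda_h$ is zero or has argument at most $\pi/N$ in absolute value. Then
\[
\phi(h,\omega)=1-\Re(\omega\lambda_h)\le\kappa_h+\frac{\pi^2}{2N^2}.
\]
Since $t_1\le4N^2$ and $2\pi^2<20$, the lemma follows.
\end{proof}

\begin{proof}[Proof of \eqref{e.conv1} and of Theorem~\ref{t.general}(b)]
Apply Lemma~\ref{l.lift} with $t_0=\tmix$, $\e=3/4$ and $\delta=1/(224\ell)$. The exponent conjugate to $p$ is $p'=1+224\ell$. The triangle inequality in $\ell^{p'}(\HH)$ and the Hausdorff--Young inequality give
\[
Z(p't_1/2)^{1/p'}\le\frac{e^{20}}N\sum_j\|\hat g_j\|_{\ell^{p'}}\le\frac{e^{20}}N\sum_j\|g_j\|_p\le e^{23}.
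\]
By Lemma~\ref{l.basic}(b) and (c), $\tau\le2p't_0+(23p'+2)t_0\le C\ell t_0$. This is \eqref{e.conv1}.

In continuous time, this argument and Lemma~\ref{l.basic} use nothing about sandpiles. With $m=1/\mu_\star$ and $\phi$ in place of $\kappa$, they prove Theorem~\ref{t.general}(b).
\end{proof}

\section{A Logarithmic Sobolev Inequality}\label{s.lsi}

The Hausdorff--Young inequality passes from $L^{1+\delta}$ to $L^2$ at the price of multiplying the time by about $1/\delta$. Hypercontractivity will do the same at an additive price of order $T\log(1/\delta)$. We obtain it from the following inequality, which strengthens (F2) up to the constant.

\begin{prop}\label{p.lsi}
For every $o\in V$ and every $\psi:\G\to\R$,
\[
\Ent_U(\psi^2)\le3d_*^2\sum_{u\in V}\|\psi(\cdot+\sigma_u-\sigma_o)-\psi\|_2^2 .
\]
\end{prop}

\begin{proof}
The plan is to interpolate $\psi$ to a torus, which is a product of circles in the coordinates given by the columns of the Laplacian. We use two classical inequalities, both of which tensorize. For any probability on $\{0,1\}$, we have $\Ent(g^2)\le\frac12(g(1)-g(0))^2$ \cite[Theorem A.2]{DS}. On $\R/\Z$, we have $\Ent(g^2)\le\frac1{2\pi^2}\int(g')^2$ \cite[Section 5.7]{BGL}.

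By replacing $\psi$ with $|\psi|+c$ and letting $c\downarrow0$, we may assume $\psi>0$. Put $\sigma_u'=\sigma_u-\sigma_o$ and $a_u=\|\psi(\cdot+\sigma'_u)-\psi\|_2$. Let $J=V\setminus\{o\}$, and lift $\psi$ to $\Z^J$ through the surjection $z\mapsto\sum_uz_u\sigma'_u$. Let $w$ be a vertex of largest degree. For $v\ne w$, let $b_v\in\Z^J$ be column $v$ of $\Db$ with entry $o$ deleted. These $n-1$ vectors are linearly independent. The columns of $\Db$ sum to zero, so \eqref{e.relation} also holds for the $\sigma'_u$, and the $b_v$ are periods of $\psi$. Let $L$ be the lattice they generate.

For $y\in\R^J$, let $\xi$ be a random point of $\Z^J$ with independent coordinates, where $\xi_u-\lfloor y_u\rfloor$ is Bernoulli with mean $\sin^2(\frac\pi2\{y_u\})$. Let $\xi^u$ be $\xi$ with coordinate $u$ replaced by $\lfloor y_u\rfloor$. Define
\[
\Phi(y)=\big(\EE_y\psi(\xi)^2\big)^{1/2},\qquad W_u(y)=\EE_y\big(\psi(\xi^u+e_u)-\psi(\xi^u)\big)^2 .
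\]
The function $\Phi$ is $L$-periodic and continuously differentiable. Now let $y$ be uniform on $\R^J/L$. Then $\lfloor y\rfloor$ is uniform on $\Z^J/L$ and independent of $\{y\}$. So $\xi$ and each $\xi^u$ project to uniform elements of $\G$, and $\int W_u=a_u^2$. Conditioning on $y$ and using the two classical inequalities gives
\begin{equation}\label{e.lsi1}
\Ent_U(\psi^2)=\int\Ent_y\big(\psi(\xi)^2\big)+\Ent(\Phi^2)\le\frac12\sum_ua_u^2+\frac1{2\pi^2}\sum_{v\ne w}\int(b_v\cdot\nabla\Phi)^2 .
\end{equation}

To bound $\partial_u\Phi$, write $\Phi^2=c_0^2\cos^2\beta+c_1^2\sin^2\beta$, where $\beta=\frac\pi2\{y_u\}$ and $c_i=(\EE_y\psi(\xi^u+ie_u)^2)^{1/2}$. Cauchy--Schwarz gives $(c_0+c_1)\sin\beta\cos\beta\le\Phi$. Therefore
\[
|\partial_u\Phi|=\frac\pi2\,\frac{|c_1^2-c_0^2|\sin\beta\cos\beta}\Phi\le\frac\pi2|c_1-c_0|\le\frac\pi2\sqrt{W_u},
\]
and so $\int(\partial_u\Phi)^2\le\frac{\pi^2}4a_u^2$. We set $\partial_o\Phi=0$, which is consistent with $a_o=0$.

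Let $M$ be $\Db$ with row and column $w$ deleted, and let $|M|$ be its entrywise absolute value. Both are symmetric with absolute row sums at most $2d_*$, so both have operator norm at most $2d_*$. We have $b_v\cdot\nabla\Phi=\sum_{u\ne w}M(v,u)\partial_u\Phi-1_{\{v\sim w\}}\partial_w\Phi$. Hence
\begin{equation}\label{e.lsi2}
\sum_{v\ne w}\int(b_v\cdot\nabla\Phi)^2\le\frac{\pi^2}4\Big(8d_*^2\sum_{u\ne w}a_u^2+2\deg(w)\,a_w^2\Big).
\end{equation}
For each $v\sim w$, relation \eqref{e.relation} says that $\sigma'_w=\sum_{u\ne w}M(v,u)\sigma'_u$. The triangle inequality then gives $a_w\le\sum_{u\ne w}|M(v,u)|\,a_u$. Squaring and summing over $v\sim w$ yields $\deg(w)a_w^2\le4d_*^2\sum_{u\ne w}a_u^2$. With \eqref{e.lsi1} and \eqref{e.lsi2}, this proves the proposition with constant $\frac12+2d_*^2\le3d_*^2$.
\end{proof}

Let $Q_t$ be the semigroup of the rate one walk on $\G$ with steps $\sigma_u-\sigma_o$, where $u$ and $o$ are independent uniform vertices. This walk is reversible. It acts on the character $h$ by the factor
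\[
e^{-t(1-|\lambda_h|^2)}\ge e^{-2t\kappa_h}.
\]
Its Dirichlet form is $\mathcal E(\psi)=\frac1{2n^2}\sum_{u,o}\|\psi(\cdot+\sigma_u-\sigma_o)-\psi\|_2^2$. Averaging Proposition~\ref{p.lsi} over $o$ gives $\Ent_U(\psi^2)\le6T\,\mathcal E(\psi)$. By Gross's theorem \cite{Gross}, \cite[Theorem 3.5]{DS} and duality, for $0<\delta\le1$,
\begin{equation}\label{e.hyper}
\|Q_tg\|_2\le\|g\|_{1+\delta}\qquad\text{when } t=\tfrac32T\log(1/\delta).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.window}]
The upper bound follows from Lemma~\ref{l.basic}(a) and (F2).

For the lower bound, apply Lemma~\ref{l.lift} with
\[
t_0=\max(\tmix(1-\e),T),\qquad\delta=\frac T{224\,t_0}.
\]
Since $d_*\ge2$, we have $t_0\ge4n$ and $\ell<1$. So this $\delta$ is allowed, and $t_1\le t_0+3T$. Let $t$ be as in \eqref{e.hyper}. The triangle inequality in $\ell^2(\HH)$ and Plancherel's theorem give
\[
Z(t_1+2t)^{1/2}\le\frac{e^{20}}N\sum_j\|Q_tg_j\|_2\le\frac{e^{20}}N\sum_j\|g_j\|_{1+\delta}\le\frac{e^{22}}\e .
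\]
By Lemma~\ref{l.basic}(b) and (F2),
\[
\tau\le t_0+3T+3T\log\frac{224\,t_0}T+\frac T{16}\log\frac{4e^{44}}{\e^2}.
\]
It remains to note that $t_0\le\tmix(1-\e)+T$, and that $t_0/T\le2+\tau/T$ by \eqref{e.JLP}.
\end{proof}

\section{The Smoothing Parameter}\label{s.smoothing}

The sums $Z$ and $\Theta$ differ in two ways. The second includes the vectors of $\Lambda_0$, which represent the trivial character. It also replaces each cosine by a quadratic. We show that neither difference shifts the time by more than $C(n\log n+1/\gamma)$.

Put $\Theta_0(r)=\sum_{x\in\Lambda_0}e^{-\pi r^2\|x\|^2}$. By Poisson summation, the same sum over a coset of $\Lambda_0$ in $\Lambda^*$ is at most $\Theta_0(r)$. Every $x$ in the coset of $h$ satisfies $2t\kappa_h\le4\pi^2t\|x\|^2/n$, by (F1). Summing coset by coset gives
\begin{equation}\label{e.cosets}
\Theta\Big(\sqrt{4\pi t/n+r^2}\Big)\le Z(t)\,\Theta_0(r)\qquad(t\ge0,\ r>0).
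\end{equation}

\begin{prop}\label{p.taueta}
For every $G$,
\[
\Big|\tau-\frac{n\eta^2}{4\pi}\Big|\le Cn\log n+\frac2\gamma .
\]
\end{prop}

\begin{proof}
\emph{Lower bound on $\tau$.} The lattice $\Lambda_0$ is dual to a lattice of rank $n-1$ generated by vectors of length at most $\sqrt2$. So (F3) gives $\Theta_0(r)\le6/5$ for $r^2=\frac2\pi\log(12n)$. At $t=\tau+1/\gamma$ we have $Z(t)\le1+e^{-2}/4$. The product of these two bounds is less than $5/4$, so \eqref{e.cosets} gives $\eta^2\le4\pi t/n+r^2$.

\emph{Upper bound on $\tau$.} Put $\delta=2\pi(\log n)/\eta^2$. If $\delta>1$, then $\tau\le Cn\log n$ by \eqref{e.JLP}. So assume $\delta\le1$, and let
\[
t=(1+\delta)\frac{n\eta^2}{4\pi}=\frac{n\eta^2}{4\pi}+\frac{n\log n}2 .
\]
By Lemma~\ref{l.basic}(b), it is enough to show that $Z(t)\le10$. On $\R/\Z$ define
\[
F(x)=e^{-\frac{2t}n(1-\cos2\pi x)},\qquad\vartheta(x)=\sum_{j\in\Z}e^{-\pi\eta^2(x+j)^2}.
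\]
Let $x_0=\sqrt{3\delta/(2\pi^2)}<1/2$. For $|x|\le x_0$ we have $1-\cos2\pi x\ge2\pi^2x^2(1-\delta/2)$, and so $F(x)\le e^{-\pi\eta^2x^2}$. For $x_0\le|x|\le1/2$ we have $F(x)\le F(x_0)\le n^{-3}$. Thus $F\le\vartheta+n^{-3}$.

The Fourier coefficients of $\vartheta$ are positive. The zeroth one is $1/\eta$, which is at least $n^{-2}$ by \eqref{e.etabounds}. So each coefficient of $\vartheta+n^{-3}$ is at most $1+1/n$ times the corresponding coefficient of $\vartheta$. The Haar average of a smooth function over a closed subgroup $H$ of a torus is the sum of its Fourier coefficients over the annihilator of $H$. Therefore, for every closed subgroup $H\le(\R/\Z)^k$ with $k\le n$,
\begin{equation}\label{e.haar}
\int_H\prod_vF(x_v)\le e\int_H\prod_v\vartheta(x_v).
\end{equation}

In continuous time take $H=\Lambda^*/\Z^{n-1}$. Then \eqref{e.haar} says that $Z(t)\le e\,\Theta(\eta)<10$.

In discrete time take $H=(\Lambda^*+\R\one)/\Z^n$. Its points correspond to the functions $e^{2\pi ic}h$ with $h\in\HH$ and $c\in[0,1)$. After multiplication by $|\HH|$, the left side of \eqref{e.haar} is
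\[
\sum_h\int_0^1e^{-2t(1-|\lambda_h|\cos2\pi c)}\,dc\ge Z(t)\int_{-1/2}^{1/2}e^{-4\pi^2tc^2}\,dc\ge\frac{Z(t)}{2\sqrt{4\pi t}},
\]
where we used $t\ge1$. The right side unfolds to
\[
e\sum_{x\in\Lambda^*}\int_\R e^{-\pi\eta^2\|x+c\one\|^2}\,dc=\frac{e\,\Theta(\eta)}{\eta\sqrt n}.
\]
Since $4\pi t\le2n\eta^2$, we get $Z(t)\le2\sqrt2\,e\,\Theta(\eta)<10$.
\end{proof}

\begin{proof}[Proof of \eqref{e.conv2}]
The upper bound follows from \eqref{e.JLP} and \eqref{e.etabounds}. For the lower bound, \eqref{e.conv1} and $\log(2+x)\le1+x$ give $\tau\le C(\tmix+n)$. Combine this with Proposition~\ref{p.taueta} and Lemma~\ref{l.basic}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.smoothing}]
The first assertion is Proposition~\ref{p.taueta} together with (F2). The rest follows from Theorem~\ref{t.window}, since $\tau/T\le\eta^2/d_*^2$ by \eqref{e.JLP}.
\end{proof}

\section{Examples}\label{s.examples}

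\subsection*{Cycles}

On the $n$-cycle, all $n-1$ nontrivial eigenvalues vanish \cite[Section 5]{JLP}, and the chain is exactly uniform after one step. So $\tmix\le\log4$ in both conventions. On the other hand, $\tau=\frac12\log(4(n-1))$, and $n\eta^2\ge\frac1\pi n\log n$ by \eqref{e.etabounds}. Thus \eqref{e.conv1} is attained up to the constant, and the term $n\log n$ in \eqref{e.conv2} is needed. This example also shows that the conclusion $\tmix\sim\tau$ requires some hypothesis.

\subsection*{Graphs of large minimum degree}

\begin{prop}\label{p.degree}
If the minimum degree $d$ of $G$ exceeds a universal constant, then
\[
\tau\ge\frac{d^2n\log d}{64\pi^2}.
\]
\end{prop}

\begin{proof}
The sum $Z$ is at least as large in discrete time as in continuous time, so we work in continuous time. Let $\rho_1\le\dots\le\rho_{n-1}$ be the eigenvalues of $\Delta$. We first show that few of them are small.

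Let $\mathsf D$ be the diagonal part of $\Delta$, and write $\mathsf D^{-1/2}\Delta\mathsf D^{-1/2}=I-K$. Then
\[
\tr K^2\le\sum_u\sum_{v\sim u}\frac1{\deg u\,\deg v}\le\frac nd ,
\]
so at most $4n/d$ eigenvalues of $K$ exceed $1/2$. On a subspace of codimension at most $4n/d$ we therefore have $\langle x,\Delta x\rangle\ge\frac12\langle x,\mathsf Dx\rangle\ge\frac d2\|x\|^2$. So the number $k$ of indices with $\rho_j<d/2$ is at most $4n/d$.

Next, walk around a spanning tree, starting and ending at $s$ and crossing each tree edge twice. This pulls functions vanishing at $s$ back to functions on a path of length $2(n-1)$ that vanish at both ends. The pullback at most doubles the Dirichlet energy, and it does not decrease the norm. By the min-max principle,
\[
\rho_j\ge2\sin^2\frac{\pi j}{4(n-1)}\ge\frac{j^2}{2n^2}.
\]

Let $\Delta'$ be the symmetric matrix with the same eigenvectors as $\Delta$ and with eigenvalues $\max(\rho_j,d/2)$. The function $k\mapsto k\log(e^2dn^2/k^2)$ is increasing on $(0,n\sqrt d\,]$. Using also $k!\ge(k/e)^k$, we get
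\[
\log\frac{\det\Delta'}{\det\Delta}\le\sum_{j\le k}\log\frac{dn^2}{j^2}\le\frac{4n}d\log\frac{e^2d^3}{16}\le\frac{12\,n\log d}d .
\]
We have $\|\Delta c\|\le\|\Delta'c\|$ for all $c$. Two applications of Poisson summation give
\begin{align*}
\Theta(r)&=\frac{\det\Delta}{r^{n-1}}\sum_{c\in\Z^{n-1}}e^{-\pi\|\Delta c\|^2/r^2}\\
&\ge\frac{\det\Delta}{\det\Delta'}\sum_{z\in\Z^{n-1}}e^{-\pi r^2\|(\Delta')^{-1}z\|^2}
\ge\frac{\det\Delta}{\det\Delta'}\big(1+2e^{-4\pi r^2/d^2}\big)^{n-1}.
\end{align*}
Take $r^2=d^2(\log d)/(8\pi)$. As $d\to\infty$, we obtain $\log\Theta(r)\ge(2-o(1))\,n/\sqrt d$, while $\log\Theta_0(r/\sqrt2)\le3n\,d^{-d^2/16}$. Now apply \eqref{e.cosets} with $t=nr^2/(8\pi)$ and with $r/\sqrt2$ in place of $r$. For large $d$ it gives $\log Z(t)\ge n/\sqrt d>1$, and so $\tau>t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.regular}]
If $d_*^2\ll d^2\log d$, then Proposition~\ref{p.degree} gives $\tau\gg T$, and Theorem~\ref{t.window} applies. If also $d^2\log d\gg\log n$, then $\tau\gg n\log n+T$. In that case $\tau\sim\frac1{4\pi}n\eta^2$ by Theorem~\ref{t.smoothing}.
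\end{proof}

\subsection*{Expanders and the hypercube}

We now work in discrete time. Let $\beta_1\le\dots\le\beta_{n-1}$ be the positive eigenvalues of $\Db$, and define $\bar\beta\ge\beta_1$ by
\[
\bar\beta^{-2}=\frac1{n-1}\sum_j\beta_j^{-2}.
\]
The following is a counterpart, for mixing times, of the inverse relationship between spectral gaps in \cite[Theorem 1.4]{JLP}.

\begin{prop}\label{p.expander}
If $G$ is $3$-edge-connected, then $\tau\ge\frac1{4\pi^2}\bar\beta^2n\log n$. Consequently, along a sequence of such graphs with $n\to\infty$:
\begin{enumerate}
\item[(a)] if $\bar\beta/d_*$ is bounded away from $0$, there is cutoff at $\tau$, which has order $d_*^2n\log n$;
\item[(b)] if $d_*\to\infty$ and $\bar\beta\ge(1-o(1))d_*$, there is cutoff at $\frac1{4\pi^2}d_*^2n\log n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Db^+$ be the pseudoinverse of $\Db$. Then $\Lambda^*=\Db^+\Z_0^n$ and $\Lambda_0=\Db^+\Db\Z^n$. We claim that the $n(n-1)$ vectors $\Db^+(e_u-e_v)$ with $u\ne v$ represent distinct nontrivial characters. This is a case of the injectivity of the Abel--Jacobi map \cite{BN}, and it can be seen directly. If $c\in\Z^n$ is not constant, then the sum of $\Db c$ over the set where $c$ is maximal is at least the number of edges leaving that set, hence at least $3$. So a nonzero vector of $\Db\Z^n$ cannot have the form $e_u-e_v$ or $e_u-e_v-e_{u'}+e_{v'}$. This proves the claim.

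The mean squared length of these vectors is $\frac2{n-1}\tr(\Db^+)^2=2\bar\beta^{-2}$. By (F1) and Jensen's inequality,
\[
\tfrac14=Z(\tau)-1\ge n(n-1)\exp\Big(-\frac{8\pi^2\tau}{\bar\beta^2n}\Big),
\]
which gives the lower bound on $\tau$. In the other direction, Theorem~\ref{t.smoothing} and \eqref{e.etabounds} give
\[
\tau\le\frac{(d_*^2+d_*)\,n\log(10n)}{4\pi^2}+C(n\log n+T).
\]
Both (a) and (b) now follow from Theorem~\ref{t.window}.
\end{proof}

Part (a) covers $3$-edge-connected expanders of bounded degree. Part (b) covers the complete graph, where $\bar\beta=n$. It also covers Erd\H os--R\'enyi graphs of mean degree $d\gg\log n$. For these, with high probability, $d_*\sim d$ and $\beta_1\ge(1-o(1))d$; see \cite[Section 3.4]{JLP}. They are $3$-edge-connected because every edge cut has size at least $\beta_1/2$.

The $d$-dimensional hypercube is $d$-edge-connected and has eigenvalue $2k$ with multiplicity $\binom dk$. So $\bar\beta\sim d$, and its sandpile chain has cutoff at
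\[
\frac{\log2}{4\pi^2}\,d^3\,2^d .
\]

\subsection*{How narrow is the window?}

The results above leave two questions open.

\begin{enumerate}
\item[1.] Is $|\tmix(\e)-\tau|\le C_\e\,d_*^2n$ on every graph? The logarithm in Theorem~\ref{t.window} arises because Proposition~\ref{p.cross} reaches only the exponent $1+\delta$ with $\delta$ of order $T/\tau$ within the available time.
\smallskip
\item[2.] Is there a sequence of $3$-regular graphs along which $\tau=O(n)$? Theorem~\ref{t.window} would not locate a cutoff for such a sequence. If there is none, then cutoff at $\tau$ holds on every sequence of $3$-regular graphs with $n\to\infty$.
\end{enumerate}

\end{document}
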